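\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\id}{\mathrm{id}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\begin{document}

\begin{center}
{\Large\bf Isolated singularities of analytic vector fields in dimension three with no polynomial topological model}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Every germ of an analytic set or function is topologically equivalent to an algebraic one. The same holds for isolated singularities of planar analytic vector fields. We prove that it fails for vector fields in dimension three: there is an entire vector field on $\R^3$ with an isolated singular point whose germ is not topologically equivalent to any polynomial or Nash germ. More generally, no countable list of analytic normal forms, each with finitely many parameters, contains all topological types of isolated singularities in $\R^3$. Our examples have cones filled with periodic orbits, and the orbits connecting these cones carry infinitely many independent topological moduli. No hyperbolicity or genericity is assumed of the competing normal forms.
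\end{abstract}

\noindent{\it 2020 Mathematics Subject Classification}: Primary: 37C15, 34C20; Secondary: 37C27, 37C29.

\section{Introduction}

Two germs of vector fields at a singular point are called {\it topologically equivalent} when a germ of homeomorphism carries the orbits of one onto the orbits of the other and respects the direction of time. A polynomial vector field that is topologically equivalent to a given germ is a {\it polynomial model} for it. Local bifurcation theory works with such models, usually obtained by truncating a normal form. Hence, a basic question is whether every analytic singularity has a polynomial model.

The answer to the corresponding question is affirmative for analytic sets, by Mostowski \cite{Most}, and for analytic functions, by Bilski, Parusi\'nski and Rond \cite{BPR}. It is also affirmative for isolated singularities of planar vector fields; see \cite{Dum77,Ec,Il} and Remark \ref{plane}. In higher dimensions truncation is known to be insufficient. Takens \cite{Tak} found {\it non-stabilizable} jets, no finite extension of which determines a topological type, and Dumortier \cite{Dum86} found them in $\R^3$. These results compare germs with a common jet. They do not exclude a polynomial model with unrelated degree, jet and eigenvalues. Genzmer and Teyssier \cite{GT} proved that some holomorphic saddle-nodes are not {\it analytically} equivalent to algebraic ones. An analytic equivalence preserves the degeneracies of a vector field, while a topological equivalence does not. We know of no published answer to the topological question in dimension three.

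We answer it negatively, using vector fields of the form
\begin{equation}\label{X}
X_\Psi:=R^{\ell+3}\,\mathbf L+R^{\ell}P\,\mathbf M+P\,\Psi\,\mathbf E .
\end{equation}
Here $R:=x^2+y^2+z^2$, $P:=z(9z^2-R)(4R-9z^2)$,
\[
\mathbf L:=x\partial_y-y\partial_x,\qquad \mathbf E:=x\partial_x+y\partial_y+z\partial_z,\qquad \mathbf M:=R\,\partial_z-z\mathbf E,
\]
and $\Psi$ is a real entire function that vanishes at the origin to order at least $2\ell+1$. By a {\it finite-parameter family} we mean a real analytic map $Y:\Omega\to\R^3$ on an open set $\Omega\subset\R^3\times\R^n$. Its {\it members} are the germs at the origin of the vector fields $Y(\cdot,\lambda)$, where $(0,\lambda)\in\Omega$. We prove that, for every countable collection of such families, some $X_\Psi$ has an isolated singularity that is not topologically equivalent to any of their members. The polynomial vector fields form one such collection.

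The proof has three steps.
\begin{enumerate}
\item The orbits connecting three cones of periodic orbits define two maps of an interval. When two words in these maps have a common hyperbolic fixed point, the ratio of the logarithms of their multipliers is a topological modulus.
\item We choose $\Psi$ so that there are infinitely many moduli, indexed by a tree, and any $k$ of them avoid a prescribed thin subset of $\R^k$.
\item In an equivalent member of a finite-parameter family, infinitely many of these moduli are values, at its parameter, of analytic functions from a fixed countable list.
\end{enumerate}
The third step is the delicate one, because the periodic orbits and connections of a model may be arbitrarily degenerate. We show that the connections that cause trouble form a closed countable set, and the tree allows us to avoid it.

Ratios of logarithms of multipliers are classical moduli; see Palis \cite{Pal}. Moduli for singularities of vector fields were studied by van Strien and Tavares dos Santos \cite{vST}. The idea of comparing an infinite-dimensional space of invariants with countably many finite-dimensional families is used, for analytic equivalence, in \cite{GT}.

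Section \ref{sec2} derives the connection maps of \eqref{X} and their dependence on $\Psi$. The tree of moduli is constructed in section \ref{sec3}. Section \ref{sec4} computes the moduli in an arbitrary finite-parameter family, and section \ref{sec5} proves the main theorem.

\section{Cones of periodic orbits}\label{sec2}

Let $r:=\sqrt R$ and $w:=z/r$, and let $\theta$ be the polar angle in the $(x,y)$-plane. Denote
\[
p(w):=w(9w^2-1)(4-9w^2),\qquad \psi:=\Psi/r^{2\ell+1}.
\]
The function $\psi$ is analytic in $(r,w,\theta)$ for $|w|<1$, including at $r=0$. After division by $R^{\ell+3}$, the vector field \eqref{X} reads
\begin{equation}\label{polar}
\dot\theta=1,\qquad \dot w=(1-w^2)\,p(w),\qquad \dot r=r\,p(w)\,\psi(r,w,\theta).
\end{equation}
Thus $X_\Psi$ has no zero off the $z$-axis. On the axis it equals $-40z^6\Psi(0,0,z)\partial_z$. So the origin is an isolated singularity whenever the coefficient of $z^{2\ell+1}$ in $\Psi$ is nonzero.

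\subsection{Connection maps}

Let $w_0:=\frac13$, $w_1:=0$ and $w_2:=\frac23$. Each circle $\Gamma_i(\rho):=\{w=w_i,\ r=\rho\}$ is a periodic orbit. The $w_i$ are simple zeros of $p$, with $p'(w_0)>0$ and $p'(w_1),p'(w_2)<0$. Consider the return map near $\Gamma_i(\rho)$ on a half-plane $\theta=\mathrm{const}$ if $i=1,2$, and its inverse if $i=0$. By \eqref{polar}, this map has the following topological property.
\begin{itemize}
\item[(P)] Its fixed points form an arc, and it preserves each side of the arc. The forward orbit of every nearby point stays nearby and converges to a point of the arc.
\end{itemize}

For $j=1,2$, let $I_j$ be the open interval between $w_0$ and $w_j$, and let $T_j$ be a primitive of $1/((1-w^2)p(w))$ on $I_j$. An orbit with $w\in I_j$ satisfies
\begin{equation}\label{dw}
\theta=\tau+T_j(w),\qquad \frac{dr}{dw}=\frac{r\,\psi(r,w,\tau+T_j(w))}{1-w^2}
\end{equation}
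for a constant $\tau\in\R/2\pi\mathbb Z$. The right-hand side is bounded on $I_j$ and is analytic in $(r,\tau)$, uniformly in $w$. Hence, $r$ has limits at both ends of $I_j$. The orbit is determined by $\tau$ and $\rho:=r(w_0)$. It goes from $\Gamma_0(\rho)$ to $\Gamma_j(\rho e^{\Phi_j(\rho,\tau)})$, where
\[
\Phi_j(\rho,\tau):=\int_{w_0}^{w_j}\frac{\psi(r(w),w,\tau+T_j(w))}{1-w^2}\,dw .
\]
The function $\Phi_j$ is analytic in $(\rho,\tau)$, including at $\rho=0$.

\begin{lem}\label{seed}
There exist $\ell$ and homogeneous polynomials $\Psi_0,\Psi_1$ of degree $2\ell+1$ such that the coefficient of $z^{2\ell+1}$ in $\Psi_0$ is $1$ and, for $\Psi=\Psi_0+t\Psi_1$,
\[
\Phi_1=c_1+(1+t)\cos\tau,\qquad \Phi_2=c_2+\cos\tau
\]
with constants $c_1,c_2$.
\end{lem}

\begin{proof}
For a real polynomial $q$ of degree at most $\ell$, the term $xR^\ell q(z^2/R)$ in $\Psi$ contributes $\mathrm{Re}(e^{\mathrm i\tau}A_j(q))$ to $\Phi_j$, where
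\[
A_j(q):=\int_{w_0}^{w_j}\frac{q(w^2)\,e^{\mathrm iT_j(w)}}{\sqrt{1-w^2}}\,dw .
\]
Even polynomials are dense in $C[0,\frac23]$, the intervals $I_j$ are disjoint, and the $T_j$ are not constant. So no nonzero real linear functional annihilates the image of $q\mapsto(A_1(q),A_2(q))\in\mathbb C^2$, where $q$ runs over all real polynomials. Choose $q_0$ and $q_1$ with images $(1,1)$ and $(1,0)$, and take $\ell\ge\deg q_0,\deg q_1$. Then let $\Psi_0:=z^{2\ell+1}+xR^\ell q_0(z^2/R)$ and $\Psi_1:=xR^\ell q_1(z^2/R)$.
\end{proof}

Fix $K$ so that, for $\Psi_0$, the orbits \eqref{dw} with $\rho\le2$ stay in the ball of radius $K/2$. We measure $\Psi$ by its supremum on the complex polydisc of radius $K$, and we let $\U$ be a small open ball about $\Psi_0$. For $\Psi\in\U$, the origin is an isolated singularity and $\Phi_j$ is $C^3$-close to $c_j+\cos\tau$ for $0\le\rho\le1$. Hence, $\Phi_j(\rho,\cdot)$ attains its maximum and its minimum at unique nondegenerate critical points $\tau_{j,+}(\rho)$ and $\tau_{j,-}(\rho)$. For each of the four {\it branches} $b=(j,\pm)$, define
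\[
m_b(\rho):=\rho\,e^{\Phi_j(\rho,\tau_b(\rho))}.
\]
Thus $m_{j,-}(\rho)$ and $m_{j,+}(\rho)$ are the smallest and the largest radii of the circles on the cone $w=w_j$ that are reached from $\Gamma_0(\rho)$. The maps $m_b$ are analytic on $[0,1]$ and have positive derivatives. They depend continuously on $\Psi$ in the $C^1$-norm, and analytically on $\Psi$ in finite-dimensional affine subspaces. Let
\[
f_j:=m_{j,+}^{-1}\circ m_{j,-}\quad(j=1,2),\qquad \Theta_0:=\frac{\log f_1'(0)}{\log f_2'(0)} .
\]
Both $f_j$ are close to $\rho\mapsto e^{-2}\rho$. The number $\Theta_0$ depends only on the terms of degree $2\ell+1$ in $\Psi$, and it equals $1+t$ at $\Psi_0+t\Psi_1$. We take $\U$ so small that the derivative of $\Theta_0$ in the direction $\Psi_1$ does not vanish on $\U$.

\begin{defn}
A {\it connection} is a pair $(b,\rho)$ with $0<\rho<1$. We identify it with the orbit \eqref{dw} labeled by $(\rho,\tau_b(\rho))$. Two connections are {\it $\delta$-close} when they have the same branch and their radii $\rho$ differ by less than $\delta$.

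A {\it word} is a finite composition of the maps $f_1^{\pm1},f_2^{\pm1}$. Evaluating $f_j$ at $\rho$, or $f_j^{-1}$ at $f_j(\rho)$, uses the connections $((j,-),\rho)$ and $((j,+),f_j(\rho))$. The {\it itinerary} of a word at a point is the list of all connections used in its evaluation, with repetitions.

A perturbation of $\Psi$ {\it keeps} a set $S$ of connections when it does not change the values $m_b(\rho)$ for $(b,\rho)\in S$.
\end{defn}

A perturbation that keeps the itinerary of a word at a point changes neither this itinerary nor the value of the word there. The derivative of the word is the product, over the itinerary, of the factors $m_b'(\rho)^{\pm1}$.

\subsection{Parametric independence}

\begin{lem}\label{subm}
Let $\Psi\in\U$ and let $S$ be a finite set of connections. There is a finite-dimensional space of polynomial perturbations of $\Psi$ on which the map
\[
\Psi\mapsto\Big(\Theta_0,\ \big(m_b(\rho),m_b'(\rho)\big)_{(b,\rho)\in S}\Big)
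\]
is a submersion at $\Psi$. In particular, all sufficiently small changes of $\Theta_0$ and of the numbers $m_b'(\rho)$, $(b,\rho)\in S$, are realized by small polynomial perturbations that keep $S$ and depend continuously on the change.
\end{lem}

\begin{proof}
The direction $\Psi_1$ changes $\Theta_0$, while multiples of $R^{\ell+1}$ do not. So it suffices to show that polynomial multiples $\Xi$ of $R^{\ell+1}$ produce arbitrary first variations of the $1$-jets of $\log m_b$ on $S$.

Since $\tau_b(\rho)$ is a critical point, its own variation does not contribute to that of $m_b$. The variational equation of \eqref{dw} therefore gives
\begin{equation}\label{var}
\frac{d}{dt}\Big|_{t=0}\log m_b(\rho;\Psi+t\Xi)=\int_{w_0}^{w_j}\kappa_b(w,\rho)\,\Xi(\gamma_b(w,\rho))\,dw .
\end{equation}
Here $\gamma_b(\cdot,\rho)$ parametrizes the connection $(b,\rho)$, and $\kappa_b>0$. The functions $\kappa_b,\gamma_b$ and their $\rho$-derivatives are bounded for $w\in I_j$ and $\rho$ in a compact subset of $(0,1)$. Hence, for $(b,\rho)\in S$, the integral \eqref{var} and its $\rho$-derivative are continuous functionals of $\Xi$ in the $C^1$-norm on a compact spherical shell. Polynomial multiples of $R^{\ell+1}$ are dense in this norm. So we may test the functionals on smooth functions.

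Fix $(b,\rho_*)\in S$. The variables $(w,\rho,\tau)$ are coordinates near this orbit. Take
\[
\Xi=\chi_1(w)\chi_2(\tau)g(\rho),
\]
where $\chi_1\ge0$ is a bump function in $I_j$, $\chi_2$ is a bump function equal to $1$ near $\tau_b(\rho_*)$, and $g$ is supported near $\rho_*$. For small supports, $\Xi$ vanishes near the other connections in $S$. Near $\rho_*$ the integral \eqref{var} is $g(\rho)$ times a nonvanishing smooth function. So its $1$-jet at $\rho_*$ is arbitrary.
\end{proof}

\section{A tree of moduli}\label{sec3}

This section uses Lemma \ref{subm} to create moduli and to place their values.

\begin{defn}
A {\it junction} $N=(q;u,v)$ consists of a point $q\in(0,1)$ and words $u,v$ such that
\[
u(q)=v(q)=q,\qquad 0<u'(q)<1,\qquad 0<v'(q)<1,
\]
and each of $u,v$ has a {\it private connection}. This is a connection in its itinerary at $q$ that occurs exactly once in the two itineraries taken together. We write $E(N)$ for the set of connections in the two itineraries. The {\it modulus} of $N$ is
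\[
\Theta(N):=\frac{\log u'(q)}{\log v'(q)} .
\]
We also count $(0;f_1,f_2)$ as a junction and call it the {\it root}. Its modulus is $\Theta_0$, and its itineraries consist of the four symbols $(b,0)$, all of which are private.
\end{defn}

A junction persists under small perturbations that keep $E(N)$; the root persists under all small perturbations. By Lemma \ref{subm}, its modulus can be moved through an interval while any given finite set of connections is kept. For a junction other than the root, we do this by changing $m_b'(\rho)$ at the private connection of $u$ only.

\begin{lem}\label{close}
Let $N$ be a junction for $\Psi\in\U$, and let $\delta>0$. Let $S$ be a finite set of connections, which contains $E(N)$ unless $N$ is the root. After an arbitrarily small polynomial perturbation that keeps $S$, there is a junction $N'$ such that every connection in $E(N')$ is $\delta$-close to an element of $E(N)$ and does not belong to $S$.
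\end{lem}

\begin{proof}
Write $N=(a;A,B)$. List the itineraries of $A$ and $B$ at $a$, one after the other, as $(b_1,a_1),\dots,(b_n,a_n)$. At a nearby point $\rho$ the $i$-th entry becomes $(b_i,\varphi_i(\rho))$, where $\varphi_i$ is strictly increasing and $\varphi_i(a)=a_i$. Decrease $\delta$ below the distance between any two distinct numbers among the $a_i$ and the radii occurring in $S$.

Choose $J:=(a,a+\eta]$ so short that, for all $\rho\in J$ and all sufficiently small perturbations that keep $S$,
\[
a<A(\rho)<\rho,\qquad a<B(\rho)<\rho,\qquad a_i<\varphi_i(\rho)<a_i+\delta .
\]
Then the connections used by $A$ and $B$ at points of $J$ are $\delta$-close to elements of $E(N)$ and are not in $S$. Further, let $i$ be the position of the private connection of $A$. The connections $(b_i,\varphi_i(\rho))$, $\rho\in J$, are pairwise distinct, and none of them arises at any other position.

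We claim that, for any $\rho\in J$ and any finite $S'\supset S$, an arbitrarily small polynomial perturbation that keeps $S'$ gives
\begin{equation}\label{meet}
A^{\mu}(\rho)=B^{\nu}(\rho)\qquad\text{for some integers }\mu,\nu\ge1 .
\end{equation}
Indeed, take a short path of such perturbations along which $\Theta(N)$ has different values at the two ends. Take a rational number $\nu_0/\mu_0$ strictly between these values. As $k\to\infty$,
\[
\frac1k\log\frac{A^{k\mu_0}(\rho)-a}{B^{k\nu_0}(\rho)-a}\longrightarrow\big(\mu_0\Theta(N)-\nu_0\big)\log B'(a).
\]
So, for one large $k$, the difference $A^{k\mu_0}(\rho)-B^{k\nu_0}(\rho)$ has opposite signs at the ends of the path. It therefore vanishes at some point of the path.

Apply the claim at $q_0:=a+\eta$ to obtain $A^\mu(q_0)=B^\nu(q_0)=:q$. Add the connections used here to the set that is kept, and apply the claim at $q$ to obtain $A^{\mu'}(q)=B^{\nu'}(q)$. The words
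\[
u:=B^{\nu}\circ A^{-\mu},\qquad v:=B^{-\nu'}\circ A^{\mu'}
\]
fix $q$. Together, they use the itinerary of $A$ once at each of the distinct points $A^k(q_0)$, $0\le k<\mu+\mu'$, and the itinerary of $B$ at some points of $J$. Hence, $(b_i,\varphi_i(q_0))$ is private for $u$, and $(b_i,\varphi_i(q))$ is private for $v$.

Finally, keep all the connections used so far and change the derivatives at these two private connections so that $u'(q)\ne1$ and $v'(q)\ne1$. After replacing $u$ or $v$ by its inverse if necessary, $N':=(q;u,v)$ is the desired junction.
\end{proof}

\begin{thm}\label{tree}
For each $k\ge1$, let $Z_k\subset\R^k$ be a countable union of compact nowhere dense sets. There exist an entire $\Psi\in\U$ and junctions $N_\sigma$ for $\Psi$, indexed by the finite sequences $\sigma$ of positive integers, with the following properties.
\begin{itemize}
\item[a.] $N_\emptyset$ is the root. Every connection in $E(N_{(\sigma,i)})$ is $\frac1i$-close to an element of $E(N_\sigma)$ and does not belong to $E(N_\sigma)$.
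\item[b.] For any distinct nonempty $\sigma_1,\dots,\sigma_k$, we have $(\Theta(N_{\sigma_1}),\dots,\Theta(N_{\sigma_k}))\notin Z_k$.
\end{itemize}
\end{thm}

\begin{proof}
There are two kinds of tasks. The first is to create $N_{(\sigma,i)}$. The second is to move a given $k$-tuple of moduli out of one of the compact sets that make up $Z_k$. Enumerate these countably many tasks so that each comes after the creation of the junctions that it needs. We start with $\Psi_0$ and perform each task by a polynomial perturbation that keeps the finite set $S$ of all connections of the junctions created so far.

Lemma \ref{close} with $\delta=\frac1i$ performs a task of the first kind. It also makes the sets $E(N_\sigma)$ pairwise disjoint. Hence, by changing derivatives at private connections, we can move the moduli of $k$ distinct junctions independently. These moduli then fill a neighborhood in $\R^k$, which performs a task of the second kind. In both cases the perturbation can be arbitrarily small.

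After the $n$-th task, membership in $\U$, the inequalities on the multipliers and the exclusions achieved so far are finitely many open conditions. So they persist under all perturbations that keep $S$ and have norm at most some $\varepsilon_n>0$. We require the later perturbations to have total norm at most $\varepsilon_n$. We also require the $n$-th perturbation to be smaller than $2^{-n}$ on the complex polydisc of radius $K+n$. The sequence then converges to an entire $\Psi\in\U$. By continuity the limit keeps every connection of every junction, so it satisfies all the requirements.
\end{proof}

\section{Moduli in finite-parameter families}\label{sec4}

Throughout this section we fix a countable collection of finite-parameter families.

\subsection{A countable class of functions}

The first lemma is the usual Leau--Fatou estimate with parameters; compare \cite[\S10]{Mil}.

\begin{lem}\label{limit}
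Let $k\ge1$, and let $G_1,G_2$ be analytic near $(s_0,0,\lambda_0)$. Assume that $c:=G_2(s_0,0,\lambda_0)<0$, and that $c>-1$ if $k=1$. For $(s,\lambda)$ near $(s_0,\lambda_0)$ and small $h>0$, the iterates of
\begin{equation}\label{nf}
(s,h)\mapsto\big(s+h^kG_1(s,h,\lambda),\ h+h^kG_2(s,h,\lambda)\big)
\end{equation}
converge to a point $(s_\infty(s,h,\lambda),0)$. The function $s_\infty$ is analytic, and $\partial s_\infty/\partial s\neq0$.
\end{lem}

\begin{proof}
Extend $G_1,G_2$ to a small complex polydisc on which $G_2$ is close to $c$. Denote the iterates by $(s_n,h_n)$. If $k=1$, then $|h_n|$ decreases geometrically while the orbit stays in the polydisc. If $k\ge2$, then $\zeta_n:=h_n^{1-k}$ satisfies
\[
\zeta_{n+1}=\zeta_n-(k-1)G_2+O(1/|\zeta_n|).
\]
For an initial point with $\mathrm{Re}\,\zeta_0>\Lambda$ and $\Lambda$ large, this gives $\mathrm{Re}\,\zeta_n>\Lambda+n|c|/2$ for as long as the orbit stays in the polydisc.

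In both cases $\sum|h_n|^k$ is uniformly convergent and arbitrarily small on a suitable complex neighborhood of a short interval $0<h<\varepsilon$. Thus the orbits that start with $(s,\lambda)$ in a smaller polydisc never leave the larger one, and $s_n$ converges uniformly. The limit is holomorphic and close to $s$. Cauchy's estimate shows that its $s$-derivative is close to $1$.
\end{proof}

\begin{lem}\label{class}
There is a countable set $\F$ of real analytic functions, defined on open subsets of Euclidean spaces, with the following properties. Their germs include those of the polynomials with rational coefficients, of $1/x$ and $\log x$, and of the components of the local flows of the given families, as functions of time, initial point and parameter. Their germs are also closed under
\begin{enumerate}
\item composition and partial differentiation;
\item solving a system of equations by the implicit function theorem;
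\item the division $G\mapsto(G(s,h,\lambda)-G(s,0,\lambda))/h$ at points with $h=0$;
\item passing from $(G_1,G_2)$ to the germs of the function $s_\infty$ in Lemma \ref{limit}.
\end{enumerate}
\end{lem}

\begin{proof}
Start with the listed functions. Applied to finitely many given functions, each operation yields germs that belong to countably many functions. Indeed, in (2) we take the pairs of boxes with rational vertices in which the solution set is an analytic graph. In (3) we take such boxes in the domain of $G$. In (4) we take the integers $k$ and such boxes on which the iterates converge to an analytic limit. Adjoin all these functions, repeat, and take the union of the countably many stages.
\end{proof}

The set $\F$ depends only on the collection. Now fix a member $Y=Y(\cdot,\lambda)$ of one of the families. We call a germ {\it admissible} when it is a germ of $F(\cdot,\lambda)$ for some $F\in\F$. We call a number admissible when it equals $F(\lambda)$ for some $F\in\F$. Treating the parameter as an additional variable, we see that admissible germs are closed under the four operations.

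A {\it section} will mean a piece of a plane $x=c$, $y=c$ or $z=c$, with $c$ rational, that is transversal to $Y$. Every nonconstant orbit crosses a section. By (1) and (2), the transition maps of $Y$ between sections are admissible.

\subsection{Regular periodic orbits and regular connections}

Assume that a homeomorphism $H$ is a topological equivalence from $X_\Psi$ to $Y$, where $\Psi\in\U$. Choose $\rho_0>0$ so that the domain of $H$ contains a neighborhood of the closure of every orbit \eqref{dw} with $0<\rho<\rho_0$. Let $\mathcal E$ be the space of connections with $\rho<\rho_0$. It is a disjoint union of four open intervals.

Let $\Pi$ be the return map of $Y$ on a section through a periodic orbit $H(\Gamma_i(\rho))$, or its inverse if $i=0$. A topological equivalence conjugates the return maps of corresponding periodic orbits, so $\Pi$ has property (P). We call this periodic orbit {\it regular} when some section has admissible local coordinates $(s,h)$ in which the orbit is at $(s_0,0)$ and
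\begin{equation}\label{reg}
\Pi(s,h)=(s+h^kG_1,\ h+h^kG_2),\qquad G_2(s_0,0)\ne0,
\end{equation}
with $G_1,G_2$ admissible. Then $s$ is a coordinate on the family of periodic orbits, and it is a continuous, strictly monotone function of $\rho$. Any two such coordinates differ by an admissible local diffeomorphism, which is induced by the transition map between the sections.

Property (P) forces $G_2(s_0,0)<0$, and also $G_2(s_0,0)>-1$ if $k=1$. This remains true after replacing $h$ by $-h$. So Lemma \ref{limit} applies on both sides of the arc, and $s_\infty$ is admissible there.

\begin{lem}\label{cycles}
All but countably many of the periodic orbits $H(\Gamma_i(\rho))$ are regular.
\end{lem}

\begin{proof}
It suffices to work locally, on one section with coordinates $(x_1,x_2)$. The fixed point set of $\Pi$ is an analytic set homeomorphic to an interval. Hence, off a discrete subset, it is a smooth analytic curve. Locally, and after exchanging the coordinates if necessary, it is a graph $x_2=g(x_1)$.

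Let $(x_2-g)^k$ be the highest power that divides both components of $\Pi-\id$. The quotient vanishes only at isolated points of the graph. Near any other point of the graph, a component $Q$ of $\Pi-\id$ satisfies $\partial_{x_2}^{k-1}Q=0$ and $\partial_{x_2}^{k}Q\ne0$ along the graph. So $g$ is admissible by (2). Put $s:=x_1$ and $h:=x_2-g(x_1)$. Then $\Pi$ has the form displayed in \eqref{reg}, with $(G_1,G_2)\ne0$ on $h=0$. The functions $G_1,G_2$ are admissible by $k$ applications of (3).

Suppose that $G_2$ vanishes identically on a piece of the line $h=0$. Then $G_1\neq0$ there. By (P), a nearby orbit $(s_n,h_n)$ with $h_0>0$ stays nearby, has $h_n>0$, and converges to a fixed point. The increments of $s_n$ have a fixed sign and are comparable to $h_n^k$. So $\sum h_n^k<\infty$. On the other hand, $h_{n+1}=h_n(1+O(h_n^k))$. Thus $h_n$ has a positive limit, which is a contradiction. Therefore, $G_2$ has only isolated zeros on $h=0$.
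\end{proof}

We call a connection $(b,\rho)\in\mathcal E$ {\it regular} when the images of its two limiting periodic orbits are regular and the germ of $m_b$ at $\rho$, written in their coordinates $s$, is admissible and has nonzero derivative.

\begin{lem}\label{conn}
The set $D$ of connections that are not regular is closed in $\mathcal E$ and countable.
\end{lem}

\begin{proof}
Regularity is an open condition. Since $m_b$ is injective, Lemma \ref{cycles} shows that all but countably many connections have regular limiting orbits. We work near one of these connections and take a small section $\Sigma$ through its image under $H$.

Follow $Y$ backward and forward from $\Sigma$ to the sections of the two limiting orbits, and then apply $s_\infty$. This gives admissible functions $\alpha$ and $\omega$ on $\Sigma$. They are the coordinates of the periodic orbits to which a point tends in negative and positive time. By Lemma \ref{limit}, $d\alpha\neq0$. Complete $\alpha$, by one of the coordinates of $\Sigma$, to admissible coordinates $(\alpha,\beta)$, and write $\omega=W(\alpha,\beta)$.

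The images of the nearby connections of the branch $b$ cross $\Sigma$ along the graph of a continuous function $\beta=g(\alpha)$. The function $W(\alpha,\cdot)$ has a strict local extremum at $g(\alpha)$. This is because $\Phi_j(\rho,\cdot)$ has one at $\tau_b(\rho)$, and $\alpha,\omega$ are strictly monotone functions of the initial and terminal radii. So the graph lies in the set $\partial_\beta W=0$, and $\partial_\beta W$ does not vanish identically on any vertical line. By the Weierstrass preparation theorem, $g$ is analytic off a discrete set.

On an interval of analyticity, let $n\ge2$ be the least integer such that $\partial_\beta^nW(\alpha,g(\alpha))$ is not identically zero. Away from the isolated zeros of this function, $g$ is obtained from $\partial_\beta^{n-1}W=0$ by the implicit function theorem. Hence, $g$ is admissible there. So is $\alpha\mapsto W(\alpha,g(\alpha))$, which represents $m_b$. The latter map is analytic and strictly monotone, so its derivative has only isolated zeros. We have discarded only countably many connections.
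\end{proof}

\begin{thm}\label{modulus}
Let $N$ be a junction with $E(N)\subset\mathcal E\setminus D$. Then $\Theta(N)$ is an admissible number.
\end{thm}

\begin{proof}
Let $N=(q;u,v)$. In a coordinate $s$ at $H(\Gamma_0(q))$, the words $u,v$ become admissible increasing local diffeomorphisms $U,V$ with a common attracting fixed point $s_0$.

Fix $\rho>q$ close to $q$, and let $\nu(n)$ be the largest integer with $v^{\nu(n)}(\rho)\ge u^n(\rho)$. Then
\begin{equation}\label{ratio}
\lim_{n\to\infty}\frac{\nu(n)}{n}=\Theta(N)\in(0,\infty).
\end{equation}
The integers $\nu(n)$ depend only on the order of points on an interval, so they can be computed from $U$ and $V$.

Let $j$ and $j'$ be the orders of vanishing of $U-\id$ and $V-\id$ at $s_0$. If $j=1$, then $|U^n(s)-s_0|$ decays exponentially with rate $U'(s_0)$. If $j\ge2$ and $U(s)=s+a(s-s_0)^j+\cdots$, then
\[
|U^n(s)-s_0|\sim\big((j-1)|a|\,n\big)^{-1/(j-1)} .
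\]
The same statements hold for $V$. Thus \eqref{ratio} implies $j=j'$ and
\[
\Theta(N)=\frac{\log U'(s_0)}{\log V'(s_0)}\quad\text{if }j=1,\qquad
\Theta(N)=\frac{U^{(j)}(s_0)}{V^{(j)}(s_0)}\quad\text{if }j\ge2 .
\]
The point $s_0$ is a simple zero of the $(j-1)$-th derivative of $U-\id$. So $s_0$ is admissible by (2), and $\Theta(N)$ is admissible by (1).
\end{proof}

\section{Nonexistence of polynomial models}\label{sec5}

\begin{thm}\label{main}
For every countable collection of finite-parameter families, there is an entire vector field on $\R^3$ with an isolated singularity at the origin whose germ is not topologically equivalent to any member of these families. In particular, there is such a germ that is not topologically equivalent to any polynomial or Nash germ.
\end{thm}

\begin{proof}
Let $\F$ be given by Lemma \ref{class}. Let $Z_k\subset\R^k$ be the union of the images of all maps $(F_1,\dots,F_k)$, where the $F_i\in\F$ are functions of $k-1$ variables, restricted to their common domain. This is a countable union of compact sets of measure zero. Choose $\Psi$ and the junctions $N_\sigma$ by Theorem \ref{tree}.

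Suppose that $X_\Psi$ is topologically equivalent to a member $Y(\cdot,\lambda)$, where $\lambda\in\R^n$. Let $D\subset\mathcal E$ be the set in Lemma \ref{conn}. Since $D$ is closed and countable, each of its points has an ordinal Cantor--Bendixson rank; see \cite[\S6.C]{Kec}. Give the points of $\mathcal E\setminus D$ the height $0$, and give a point of $D$ of rank $\xi$ the height $\xi+1$. Every point of height $0$ has a neighborhood of points of height $0$. Every other point has a punctured neighborhood in which all heights are smaller than its own.

Consider the junctions $N_\sigma$ with $\sigma\ne\emptyset$ and $E(N_\sigma)\subset\mathcal E$. By Theorem \ref{tree}(a), they include $N_{(i)}$ for all large $i$. Define the height of such a junction as the maximum height of its connections, and choose $N_\sigma$ of least height. Again by Theorem \ref{tree}(a), $E(N_{(\sigma,i)})\subset\mathcal E$ for all large $i$. If the height of $N_\sigma$ were positive, then $N_{(\sigma,i)}$ would have smaller height for large $i$. So $N_\sigma$ has height $0$, and then so does $N_{(\sigma,i)}$ for all large $i$.

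By Theorem \ref{modulus}, the moduli of these infinitely many junctions are admissible. Any $n+1$ of them therefore form a point $(F_1(\lambda),\dots,F_{n+1}(\lambda))\in Z_{n+1}$. This contradicts Theorem \ref{tree}(b).

For the last assertion, the polynomial vector fields of degree at most $d$ form one finite-parameter family for each $d$. By the Artin--Mazur description \cite[\S8.4]{BCR}, the components of a Nash germ are among the components of a solution of a polynomial system to which the implicit function theorem applies. Take the coefficients of the system as parameters and restrict to boxes with rational vertices. This gives countably many families that contain all Nash germs.
\end{proof}

\begin{rem}\label{plane}
\begin{itemize}
\item[a.] Three is the least dimension in which an isolated analytic singularity can lack a polynomial model. Dimension one is immediate. A planar analytic germ with an isolated zero satisfies a \L ojasiewicz inequality. If it has a characteristic orbit, then a finite jet determines its topological type, by Dumortier \cite{Dum77}. Otherwise it is monodromic. It is then a center or a focus by the finiteness theorem of \'Ecalle and Ilyashenko \cite{Ec,Il}, and so it has a linear model.
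\item[b.] The examples can be taken arbitrarily close to the homogeneous polynomial field $X_{\Psi_0}$. They have uncountably many topological types, since any countable set of examples can be added to the collection in Theorem \ref{main}.
\end{itemize}
\end{rem}

\section{Conclusion}

We have shown that isolated singularities of analytic vector fields need not have polynomial models in dimension three, the first dimension in which this can happen. The obstruction applies to every countable list of analytic normal forms with finitely many parameters. It consists of infinitely many independent moduli, carried by the connections between cones of periodic orbits. The examples are obtained by a limiting process and are not explicit. Because of these cones, they are also highly nongeneric. Our argument does not decide whether every germ outside a set of infinite codimension has a polynomial model.

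\end{document}
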